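\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]

\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\Lat}[1]{\mathrm{Lat}(#1)}
\newcommand{\Alg}[1]{\mathrm{Alg}(#1)}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\tb}{\vartriangleleft}

\begin{document}

\title{Nests as invariant subspace lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $X$ be a separable Banach space and $\cl N$ be a maximal nest in $X.$ We prove that $\cl N$ is the lattice of all invariant subspaces of a nuclear quasinilpotent operator. We deduce that a chain is attainable as the invariant subspace lattice of a Hilbert space operator if and only if it is order isomorphic to a compact subset of the real line. Every infinite chain of this kind is attained on every infinite dimensional separable Banach space. We also characterize the completely distributive lattices attained by compact operators, and the spectra of unicellular operators.
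\end{abstract}

\maketitle

\section{Introduction}

A lattice is called attainable if it is isomorphic to the lattice $\Lat{T}$ of all invariant subspaces of a Hilbert space operator $T.$ Deciding which lattices are attainable is a classical problem, see \cite{ros} and \cite[Chapter 4]{rr}. Its most studied case is that of chains, in which the operator is called unicellular. Ringrose proved that every compact operator leaves a maximal nest invariant \cite{ring}, and one may ask conversely which maximal nests are the whole lattice of some operator.

The known chains have been obtained by separate constructions. The Volterra integration operator attains $[0,1]$ \cite{dix}, \cite{don}, and certain weighted shifts attain $\omega+1$ \cite{don}; for shifts on Banach spaces see \cite{grab}. Harrison and Longstaff attained $\omega+\omega+1$ \cite{hl}, Domar attained $\mathbb Z\cup\{\pm\infty\}$ \cite{dom}, and other examples appear in \cite{ros}, \cite{bar}. The most general result known to us is due to Barr\'ia and Davidson \cite{bd}. On $\ell^p$ and $c_0$ they attain the chains $\alpha+L+\beta^*,$ where $\alpha,\beta$ are countable ordinals and $L$ belongs to the short list of earlier examples, together with some further nests.

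In this paper we solve the problem for chains. We prove that every maximal nest in a separable Banach space is equal to $\Lat{T}$ for a nuclear quasinilpotent operator $T,$ and that the attainable chains are the order types of the compact subsets of $\mathbb R$ (Theorem \ref{main}, Corollary \ref{chains}). For instance, every infinite dimensional separable Banach space carries an operator whose invariant subspaces are ordered like the Cantor set.

The main tool comes from the work of Eleftherakis on Morita equivalence of nest algebras \cite{ele}. He separates the atomic part of a nest from the continuous part. On the latter he perturbs a rank one operator until it jumps over an interval, and then factors it through a vector in the corresponding interval of another nest \cite[Lemma 2.2]{ele}. Sums of such products approximate the identity of the continuous part. We iterate this factorization, so that a rank one operator $y\otimes\phi$ passes through a finite nest of any given length. We put a Jordan block on the finite nest and add a small multiple of it to a given finite rank operator. Every invariant subspace of the sum then either contains $y$ or is annihilated by $\phi.$ By a compactness argument, in the spirit of Lomonosov's \cite{lom}, a quantitative form of this property survives small perturbations, and Baire's theorem completes the proof. For other uses of category in invariant subspace problems see \cite{gmm}.

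No function theory is needed. On Hilbert space, unicellularity is classically related to de Branges' ordering theorem \cite{db}, \cite{gk}. It seems likely that the Hilbert space case of Theorem \ref{main} could also be reached by applying that theorem to Krein strings and using the Similarity Theorem \cite{dav}. We have not found such a derivation in the literature.

In section 3 we go beyond chains and determine the completely distributive lattices which are attained by compact operators.

In section 4 we turn to the spectrum. Foia\c s and Williams found a unicellular operator whose spectrum is not a single point \cite{fw}. We prove that every nonempty compact connected subset of the plane occurs, together with any prescribed maximal nest in an infinite dimensional separable Hilbert space.

Hilbert space operators without nontrivial invariant subspaces have recently been announced, see for instance \cite{ccfh}. Our results are independent of these examples. We do not decide which nonmaximal nests are equal to the lattice of a noncompact operator.

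\bigskip

We now fix our terminology. Banach spaces are complex, subspaces are closed, $Ball(X)$ is the closed unit ball of $X,$ and $N^\bot\subset X^*$ is the annihilator of a subspace $N.$ For $y\in X$ and $\phi\in X^*$ we write $y\otimes\phi$ for the operator $f\mapsto\phi(f)y.$ If $\xi$ is a vector in a Hilbert space, $\xi^*$ is the functional $\langle\cdot,\xi\rangle.$ The nuclear norm is denoted by $\|\cdot\|_1.$ A \textbf{Volterra operator} is a compact quasinilpotent operator. A norm limit of Volterra operators is a Volterra operator. We shall use the theorem of Aronszajn and Smith \cite{as}: a compact operator on a space of dimension greater than one has a nontrivial invariant subspace.

Let $\cl L$ be a complete lattice. For $N,M\in\cl L$ we put
$$N_-=\vee\{K\in\cl L: N\not\le K\},$$
and we write $N\tb M$ if $M\not\le N_-.$ Equivalently, every family whose join dominates $M$ has a member which dominates $N.$ Thus $N\tb M$ implies $N\le M,$ and $N'\le N\tb M\le M'$ implies $N'\tb M'.$ We call $P\in\cl L$ a \textbf{prime} if $P\tb P.$ In that case every $K\in\cl L$ satisfies exactly one of the relations $P\le K,$ $K\le P_-.$

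A \textbf{subspace lattice} in $X$ is a family $\cl L$ of subspaces which contains $0$ and $X$ and is closed under arbitrary intersections and closed spans. The algebra of operators leaving its members invariant is $\Alg{\cl L}.$ The \textbf{atoms} of $\cl L$ are the spaces $P/(P\cap P_-),$ where $P$ is a prime. A \textbf{nest} is a totally ordered subspace lattice. In a nest $N_-=\vee\{K:K<N\},$ and the primes are the members which have an immediate predecessor. A nest is \textbf{maximal} if all its atoms are one dimensional. This is the same as being maximal among the chains of subspaces.

\section{Attainability of nests}

In this section we fix a separable Banach space $X$ and a subspace lattice $\cl L$ in $X$ whose atoms, if there are any, are one dimensional. The main result is Theorem \ref{main}. The first part of its proof will be used again in section 3, so we do not yet assume that $\cl L$ is a nest.

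For $y\in X$ let $[y]$ be the smallest member of $\cl L$ containing $y.$ For $\phi\in X^*$ let $Z(\phi)$ be the largest member of $\cl L$ on which $\phi$ vanishes. We denote
$$A=\Alg{\cl L},\qquad \cl R=\{y\otimes\phi\in A:\phi(y)=0\},\qquad \cl F=\spn\,\cl R,$$
and we let $\cl V$ be the closure of $\cl F$ in the Banach space of nuclear operators. Part (i) of the next lemma is Longstaff's criterion \cite{long}.

\begin{lemma}\label{rank}
(i) If $N\in\cl L,$ $y\in N$ and $\phi\in(N_-)^\bot,$ then $y\otimes\phi\in A.$

(ii) If $y\otimes\phi\in A$ and $\phi$ does not vanish on $[y],$ then $[y]$ is a prime and $\phi(y)\ne0.$ In particular $[y]\subset Z(\phi)$ whenever $y\otimes\phi\in\cl R.$

(iii) $A\cl RA\subset\cl R.$ The space $\cl F$ is an ideal of $A$ consisting of nilpotent operators, and $\cl V$ consists of Volterra operators in $A.$
\end{lemma}
\textbf{Proof} (i) Every member of $\cl L$ contains $N$ or is contained in $N_-.$

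(ii) Put $P=[y].$ If $K\in\cl L$ does not contain $P,$ then $y\notin K,$ so $\phi$ vanishes on $K.$ Hence $\phi$ vanishes on $P_-$ but not on $P,$ and $P$ is a prime. By minimality $y\notin P\cap P_-.$ Therefore $P=\mathbb Cy+(P\cap P_-)$ and $\phi(y)\ne0.$

(iii) If $y\otimes\phi\in\cl R$ and $a,b\in A,$ then $a(y\otimes\phi)b=ay\otimes(\phi\circ b),$ and $\phi(bay)=0$ because $bay\in[y].$ So $\cl F$ is an ideal. All powers of a member of $\cl F$ are finite rank operators with trace zero, so this member is nilpotent. The claim about $\cl V$ follows. $\qquad\Box$

\bigskip

We call an operator $R\in\cl R$ \textbf{long} if, for every $n,$ it is a product of $n$ members of $\cl R.$ We denote by $\cl J$ the linear span of the long operators, and we put
$$\cl G=\{S\in\cl F: Sf\in\overline{\cl Jf}\;\;\text{for all}\;\;f\in X\}.$$
By Lemma \ref{rank}, $\cl J$ is an ideal of $A.$ It follows that $\cl G$ is also an ideal of $A.$

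The next lemma factors a long operator through a finite nest which does not interact with given finite dimensional data.

\begin{lemma}\label{factor}
Let $y\otimes\phi\ne0$ be long, let $E\subset X$ and $F\subset X^*$ be finite dimensional, and let $n\ge1.$ There exist $u_1,\dots,u_n\in X,$ annihilated by $F,$ and $\psi_1,\dots,\psi_n\in E^\bot,$ such that $\psi_j(u_i)=\delta_{ij}$ and the operators
$$y\otimes\psi_1,\;\; u_1\otimes\psi_2,\;\dots,\; u_{n-1}\otimes\psi_n,\;\; u_n\otimes\phi$$
belong to $\cl F.$
\end{lemma}
\textbf{Proof} Put $b=\dim E+\dim F+n$ and $m=nb.$ Write $y\otimes\phi=R_0R_1\cdots R_m$ with $R_k=y_k\otimes\phi_{k+1}\in\cl R.$ As the product is nonzero, we can normalize these expressions successively so that $y_0=y$ and $\phi_k(y_k)=1$ for $1\le k\le m.$ Then $\phi_{m+1}=\phi$ and
\begin{equation}\label{products}
y_k\otimes\phi_l=R_k\cdots R_{l-1}\in\cl R\qquad(0\le k<l\le m+1).
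\end{equation}
In particular $\phi_l(y_k)=0$ for $k<l.$ For $1\le i\le n$ define
$$U_i=\spn\{y_k:(i-1)b<k\le ib\},\quad \Psi_i=\spn\{\phi_k:(i-1)b<k\le ib\}.$$
The matrix of the pairing between $U_i$ and $\Psi_i$ is triangular with unit diagonal. So both spaces have dimension $b$ and the pairing is nondegenerate.

Suppose that $u_j\in U_j$ and $\psi_j\in\Psi_j$ have been chosen for $j<i.$ The vectors of $U_i$ annihilated by $F$ and by $\psi_1,\dots,\psi_{i-1}$ form a space of dimension at least $\dim E+1.$ Those annihilated by $\Psi_i\cap E^\bot$ form a space of dimension at most $\dim E.$ Hence we can choose $u_i$ in the first space and $\psi_i\in\Psi_i\cap E^\bot$ with $\psi_i(u_i)=1.$ We have $\psi_j(u_i)=0$ for $j<i$ by this choice, and for $j>i$ by (\ref{products}). The listed operators belong to $\cl F$ by (\ref{products}). $\qquad\Box$

\begin{lemma}\label{jordan}
Let $S\in\cl F$ and let $y\otimes\phi\ne0$ be long. There exists $W\in\cl F$ such that, for every $\delta>0,$ the operator $T=S+\delta W$ satisfies
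$$f\in X,\;\;\phi(f)\ne0\;\;\Rightarrow\;\; y\in\spn\{T^kf:k\ge1\}.$$
\end{lemma}
\textbf{Proof} Choose $n\ge1$ with $S^n=0.$ Apply Lemma \ref{factor} to $E=\mathbb Cy+S(X)$ and $F=\mathbb C\phi+S^*(X^*),$ and put
$$W=y\otimes\psi_1+u_1\otimes\psi_2+\dots+u_{n-1}\otimes\psi_n+u_n\otimes\phi.$$
Since $Su_i=0,$ $\phi(u_i)=0,$ $\psi_i\circ S=0$ and $\psi_i(y)=0,$ we have
$$Tu_i=\delta u_{i-1},\qquad \psi_i\circ T=\delta\psi_{i+1}\qquad(1\le i\le n),$$
where $u_0=y$ and $\psi_{n+1}=\phi.$ Define
$$Y_0=\spn\{S^ky:k\ge0\},\qquad Y=Y_0+\spn\{u_1,\dots,u_n\}.$$
The space $Y_0$ is contained in $E\cap[y],$ so it is annihilated by every $\psi_i$ and by $\phi.$ Thus $T=S$ on $Y_0.$ It follows that $Y_0$ and $Y$ are invariant under $S$ and $T,$ and that $T|_Y$ is nilpotent with cyclic vector $u_n.$ So $T|_Y$ is a single Jordan block and its invariant subspaces are totally ordered.

Let $\phi(f)\ne0.$ As $W(X)\subset Y,$ the identity
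$$T^{k+1}f-S^{k+1}f=S(T^kf-S^kf)+\delta WT^kf$$
shows inductively that $T^kf-S^kf\in Y.$ In particular $T^nf\in Y.$ On the other hand $\psi_1(T^nf)=\delta^n\phi(f)\ne0,$ so $T^nf\notin Y_0.$ The invariant subspace of $T|_Y$ generated by $T^nf$ therefore contains $Y_0,$ and hence $y.$ $\qquad\Box$

\bigskip

Let $\Omega=Ball(X^{**})\times Ball(X^*),$ which is compact in the product of the $w^*$ topologies. For $\omega=(f,g)\in\Omega$ and $S\in B(X)$ we put $\omega(S)=f(S^*g).$ Then $|\omega(S)|\le\|S\|.$ The function $\omega\mapsto\omega(S)$ is continuous if $S$ has finite rank, and so also if $S\in\cl V.$ Let $\Omega_0$ be the closure in $\Omega$ of the set
$$\{(f,g)\in Ball(X)\times Ball(X^*): g(\cl Jf)=0\}.$$
By continuity, every $\omega\in\Omega_0$ vanishes on $\cl G.$

\begin{definition}\label{test}
A \textbf{test} is a compact set of one of the following forms, where $k\in\mathbb N$:

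(a) $\{\omega\in\Omega:|\omega(R)|\ge1/k\},$ with $R$ long,

(b) $\{\omega\in\Omega_0:|\omega(R)|\ge1/k\},$ with $R\in\cl R.$

An operator $T\in B(X)$ \textbf{passes} the test $C$ if for every $\omega\in C$ there exists $n\ge1$ with $\omega(T^n)\ne0.$
\end{definition}

\begin{lemma}\label{countable}
There is a sequence of tests $(C_m)$ such that $\Lat{T}\subset\Lat{\cl F}$ for every $T\in B(X)$ which passes all of them.
\end{lemma}
\textbf{Proof} Since $X$ is separable, the strong operator topology is second countable on bounded sets. So every subset of $B(X)$ has a countable strongly dense subset. Choose such a subset of the set of long operators, and one of $\cl R.$ Take all the corresponding tests, of type (a) and (b) respectively.

Let $T$ pass these tests and let $M\in\Lat{T}.$ If $f\in Ball(M)$ and $g\in Ball(M^\bot),$ then $\omega=(f,g)$ vanishes on every $T^n,$ so it belongs to none of the chosen tests. The tests of type (a) give $g(\cl Jf)=0,$ whence $\omega\in\Omega_0.$ The tests of type (b) now give $g(\cl Ff)=0.$ By the Hahn-Banach theorem $\cl FM\subset M.$ $\qquad\Box$

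\bigskip

For the tests of type (b) we need a hypothesis on the atoms. A \textbf{triangular system} is a finite, possibly empty, biorthogonal system $(e_i,e_i^*)_{i=1}^m$ such that $e_i\otimes e_j^*\in\cl F$ for $i<j.$ Its algebra is $\cl T=\spn\{e_i\otimes e_j^*:i<j\}.$

\begin{definition}\label{propT}
The lattice $\cl L$ is \textbf{locally triangular} if for all $S_1,\dots,S_r\in\cl F$ and $\epsilon>0$ there is a triangular system, with algebra $\cl T,$ such that every $S_i$ has distance less than $\epsilon$ from $\cl G+\cl T$ in the nuclear norm.
\end{definition}

\begin{lemma}\label{dense}
If $\cl L$ is locally triangular and $C$ is a test, the operators in $\cl F$ which pass $C$ are dense in $\cl V.$
\end{lemma}
\textbf{Proof} It suffices to approximate a given $S\in\cl F.$ We may assume that $C\ne\emptyset.$

Suppose that $C$ has type (a), with $R=y\otimes\phi.$ Let $T=S+\delta W$ be as in Lemma \ref{jordan}, with $\delta$ small, and let $\omega=(f,g)\in C.$ Choose $x\in X$ which agrees with $f$ on the finite dimensional space $\mathbb C\phi+T^*(X^*).$ Then $\phi(x)g(y)=\omega(R)\ne0$ and $\omega(T^n)=g(T^nx)$ for $n\ge1.$ Since $y\in\spn\{T^nx:n\ge1\},$ one of these numbers is nonzero.

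Suppose that $C$ has type (b), and let $0<\epsilon<1/k.$ Choose a triangular system $(e_i,e_i^*)_{i=1}^m$ and operators $G,G'\in\cl G,$ $V,V'\in\cl T$ with
$$\|S-G-V\|_1<\epsilon,\qquad \|R-G'-V'\|_1<\epsilon.$$
After a small change of $V$ we may assume that $e_i^*(Ve_{i+1})\ne0$ for all $i<m.$ Put $T=G+V.$ Since $\cl G$ is an ideal, $T^n-V^n\in\cl G$ for all $n\ge1.$

Let $\omega=(f,g)\in\Omega_0$ vanish on every $T^n,$ $n\ge1,$ and hence on every $V^n.$ The vector $x=\sum_jf(e_j^*)e_j$ satisfies $\omega(U)=g(Ux)$ for $U\in\cl T.$ If $x\ne0$ and $j$ is the last index with $f(e_j^*)\ne0,$ then
$$\spn\{V^nx:n\ge1\}=\spn\{e_i:i<j\},$$
and this space contains $V'x.$ So $\omega(V')=0,$ which is also true if $x=0.$ It follows that $|\omega(R)|<\epsilon$ and $\omega\notin C.$ Thus $T$ passes $C.$ $\qquad\Box$

\begin{theorem}\label{generic}
If $\cl L$ is locally triangular, the set of $T\in\cl V$ with $\Lat{T}=\Lat{\cl F}$ contains a dense $G_\delta$ subset of $\cl V.$
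\end{theorem}
\textbf{Proof} Let $T\in\cl V$ pass a test $C.$ The functions $\omega\mapsto\omega(T^n)$ are continuous and $C$ is compact, so there exist $r\in\mathbb N$ and $\gamma>0$ such that $\max_{1\le n\le r}|\omega(T^n)|\ge\gamma$ on $C.$ Therefore every operator close enough to $T$ passes $C.$ Together with Lemma \ref{dense}, this shows that the operators in $\cl V$ passing $C$ form a dense open set. By Baire's theorem and Lemma \ref{countable} we have $\Lat{T}\subset\Lat{\cl F}$ on a dense $G_\delta$ set. The reverse inclusion holds for every $T\in\cl V.$ $\qquad\Box$

\begin{lemma}\label{nest}
If $\cl L$ is a maximal nest, then $\Lat{\cl F}=\cl L$ and $\cl L$ is locally triangular.
\end{lemma}
\textbf{Proof} Observe that $y\otimes\phi\in\cl R$ whenever $K\in\cl L,$ $y\in K$ and $\phi\in K^\bot.$ Let $M\in\Lat{\cl F}$ and $f\in M.$ If $K<[f]$ then $f\notin K,$ so $K\subset\cl Ff\subset M.$ Hence $[f]_-\subset M.$ Since $[f]=[f]_-+\mathbb Cf,$ we get $[f]\subset M.$ Thus $M=\vee\{[f]:f\in M\}\in\cl L,$ and $\Lat{\cl F}=\cl L.$

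Suppose that there are infinitely many members of $\cl L$ between $N$ and $N'>N,$ and let $y\in N,$ $\phi\in(N')^\bot.$ For any $n$ we can choose $N=N_0<\dots<N_n=N'$ in $\cl L,$ and $u_i\in N_i,$ $\psi_i\in N_{i-1}^\bot$ with $\psi_i(u_i)=1.$ The factorization
\begin{equation}\label{chain}
y\otimes\phi=(y\otimes\psi_1)(u_1\otimes\psi_2)\cdots(u_n\otimes\phi)
\end{equation}
shows that $y\otimes\phi$ is long. This has two consequences for a nonzero operator $y\otimes\phi\in\cl R,$ for which we know that $[y]\subset Z(\phi).$

\medskip

(1) \emph{If $[y]$ is not a prime, then $y\otimes\phi\in\cl G.$} Indeed, $y$ is a limit of vectors $y_k$ lying in members of $\cl L$ smaller than $[y].$ As $[y]$ has no immediate predecessor, every $y_k\otimes\phi$ is long.

(2) \emph{If $Z(\phi)$ has no immediate successor, then $y\otimes\phi\in\cl G.$} Indeed, $Z(\phi)$ is the intersection of the larger members of $\cl L.$ If $\phi(f)\ne0,$ there is $K>Z(\phi)$ with $f\notin K,$ and so there is $\psi\in K^\bot$ with $\psi(f)=\phi(f).$ The operator $y\otimes\psi$ is long and agrees with $y\otimes\phi$ at $f.$

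\medskip

We consider biorthogonal systems $(e_P,e_P^*)_{P\in\Phi},$ where $\Phi$ is a finite set of primes, $e_P\in P$ and $e_P^*\in(P_-)^\bot.$ Listed in increasing order, such a system is triangular. Its idempotent $\pi=\sum_{P\in\Phi}e_P\otimes e_P^*$ belongs to $A.$ Given a nonzero $R=y\otimes\phi\in\cl R,$ we claim that the system can be enlarged so that
\begin{equation}\label{corner}
(I-\pi)R\in\cl G,\qquad R(I-\pi)\in\cl G.
\end{equation}
Each of these relations is preserved by further enlargement, because the new idempotent $\pi'$ satisfies $I-\pi'=(I-\pi')(I-\pi)=(I-\pi)(I-\pi').$ So we can treat them one at a time.

Put $y'=(I-\pi)y.$ If the first relation fails, then by (1) the space $P=[y']$ is a prime, and $P=P_-+\mathbb Cy'.$ All the functionals of the system annihilate $y',$ so $P\notin\Phi.$ Choose $\psi\in(P_-)^\bot$ with $\psi(y')=1,$ and add the pair
$$e_P=y',\qquad e_P^*=\psi\circ(I-\pi).$$
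This gives a system of the same kind, with $\pi'y=y.$

Put $\phi'=\phi\circ(I-\pi).$ If the second relation fails, then by (2) we have $Z(\phi')=Q_-$ for a prime $Q.$ The functional $\phi'$ annihilates all the vectors of the system but does not vanish on $Q,$ so $Q\notin\Phi.$ Choose $v\in Q$ with $\phi'(v)=1,$ and add the pair
$$e_Q=(I-\pi)v,\qquad e_Q^*=\phi'.$$
Again we obtain a system of the same kind, now with $\phi\circ\pi'=\phi.$ This proves the claim.

Starting from the empty system, we can therefore arrange (\ref{corner}) for finitely many given members $R=y\otimes\phi$ of $\cl R.$ Then $R-\pi R\pi\in\cl G,$ and
\begin{equation}\label{compress}
\pi R\pi=\sum_{P,Q\in\Phi}e_P^*(y)\phi(e_Q)\;e_P\otimes e_Q^*.
\end{equation}
A nonzero coefficient forces $P\subset[y]\subset Z(\phi)$ and $Q\not\subset Z(\phi),$ hence $P<Q.$ So $\pi R\pi\in\cl T.$ Thus every finite subset of $\cl F$ lies in $\cl G+\cl T$ for some triangular system. $\qquad\Box$

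\bigskip

It remains to find maximal nests of a given order type in a given space.

\begin{lemma}\label{exist}
Suppose that $\dim X=\infty$ and that $\Lambda$ is an infinite compact subset of $\mathbb R.$ There exists a maximal nest in $X$ which is order isomorphic to $\Lambda.$
\end{lemma}
\textbf{Proof} A pair $s<t$ in $\Lambda$ is a \emph{jump} if $\Lambda\cap(s,t)=\emptyset.$ A \emph{partial nest} is an increasing family of subspaces $(N_s)_{s\in F},$ where $F\subset\Lambda$ is finite and contains the endpoints of $\Lambda,$ such that $N_{\min\Lambda}=0,$ $N_{\max\Lambda}=X$ and
$$\dim N_t/N_s=\mathrm{card}(\Lambda\cap(s,t])$$
for consecutive $s<t$ in $F.$ Here all infinite values are identified. An infinite dimensional Banach space has subspaces of every finite dimension, of every finite codimension, and of infinite dimension and codimension. So a partial nest can be extended to include any given point of $\Lambda.$

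Let $x\in X$ and $\epsilon>0.$ We call $d(x,N_s)-d(x,N_t)$ the oscillation of the pair $s<t,$ where $d$ denotes distance. A partial nest is \emph{$(x,\epsilon)$-fine} if every consecutive pair is a jump or has oscillation less than $\epsilon.$ We claim that every partial nest has an $(x,\epsilon)$-fine extension.

Let $s<t$ be a consecutive pair which violates the condition. We work in $X/N_s$ and put
$$B=N_t/N_s,\qquad a=\|x\|,\qquad c=d(x,B),$$
so that $\dim B\ge2$ and $a>c.$ Choose a functional $g$ of norm one with $g(x)=a.$ It does not vanish on $B.$ There are three cases.

If $s$ has an immediate successor $r$ in $\Lambda,$ let $N_r/N_s$ be a line in $B$ whose distance from $x$ is less than $c+\epsilon.$ If instead $t$ has an immediate predecessor $r,$ let $N_r/N_s=B\cap\ker g,$ whose distance from $x$ is $a.$ In these two cases both new pairs satisfy the condition.

In the remaining case choose any $r\in\Lambda\cap(s,t).$ The sets $\Lambda\cap(s,r]$ and $\Lambda\cap(r,t]$ are infinite. The function $b\mapsto d(x,\mathbb Cb)$ is continuous on the connected set $B\setminus\{0\}.$ It is equal to $a$ on $\ker g$ and has infimum $c,$ so it takes the value $(a+c)/2$ at some $b.$ Choose a functional $h$ of norm one with $h(b)=0$ and $h(x)=(a+c)/2.$ Every subspace between $\mathbb Cb$ and $B\cap\ker h$ has distance $(a+c)/2$ from $x.$ Let $N_r/N_s$ be such a subspace, with infinite dimension and infinite codimension in $B.$ Each new pair has half of the old oscillation. So the claim follows after finitely many steps.

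Now extend repeatedly, starting from the partial nest $\{0,X\}.$ We include the points of a countable dense subset of $\Lambda$ which contains the endpoints of all jumps, and we apply the claim for $\epsilon=1/k$ and for $x$ in a countable dense subset of $X.$ The result is a strictly increasing family $(N_s)_{s\in D}.$ By approximation, it contains an $(x,\epsilon)$-fine partial nest for every $x\in X$ and $\epsilon>0.$ For $t\in\Lambda$ put
$$N_t=\cap\{N_s:s\in D,\;s\ge t\}.$$
If $t<t'$ in $\Lambda,$ then $[t,t']$ contains two points of $D.$ So this family is strictly increasing, and it has one dimensional quotients at the jumps.

Suppose that $t$ is a limit of smaller points of $\Lambda,$ and let $x\in N_t.$ In an $(x,\epsilon)$-fine partial nest, the consecutive pair with $s<t\le s'$ is not a jump. Since $x\in N_{s'}$ we get $d(x,N_s)<\epsilon.$ Hence $N_t=\vee_{r<t}N_r.$ Similarly, suppose that $t$ is a limit of larger points, and let $x\in\cap_{r>t}N_r.$ The consecutive pair with $s\le t<s'$ gives $d(x,N_t)\le d(x,N_s)<\epsilon.$ Hence $N_t=\cap_{r>t}N_r.$ It follows that $\{N_t:t\in\Lambda\}$ is a maximal nest. $\qquad\Box$

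\bigskip

These results combine to give our main theorem.

\begin{theorem}\label{main}
A. For a nest $\cl N$ in a separable Banach space the following are equivalent:

(i) $\cl N$ is maximal.

(ii) $\cl N=\Lat{T}$ for a nuclear Volterra operator $T.$

(iii) $\cl N=\Lat{T}$ for a compact operator $T.$

B. For an infinite chain $L$ the following are equivalent:

(i) $L$ is order isomorphic to a compact subset of $\mathbb R.$

(ii) On every infinite dimensional separable Banach space there is a nuclear Volterra operator $T$ with $\Lat{T}\cong L.$

(iii) On some separable Banach space there is a bounded operator $T$ with $\Lat{T}\cong L.$
\end{theorem}
\textbf{Proof}

A. The implication (i)$\Rightarrow$(ii) follows from Theorem \ref{generic} and Lemma \ref{nest}, and (ii)$\Rightarrow$(iii) is clear. If (iii) holds, $T$ induces on every atom a compact operator without nontrivial invariant subspaces. So the atoms are one dimensional.

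B. The implication (i)$\Rightarrow$(ii) follows from Lemma \ref{exist} and part A, and (ii)$\Rightarrow$(iii) is clear. Suppose that (iii) holds, and let $(x_k)$ be dense in the unit ball. The function
$$N\mapsto-\sum_k2^{-k}d(x_k,N)$$
is strictly increasing on $\Lat{T}.$ By a theorem of Debreu \cite{deb}, a chain which admits a strictly increasing real function admits one which is continuous in the order topology. The chain $\Lat{T}$ is complete, hence compact in this topology, and (i) follows. $\qquad\Box$

\begin{corollary}\label{chains}
A chain with at least two elements is attainable if and only if it is order isomorphic to a compact subset of $\mathbb R.$
\end{corollary}
\textbf{Proof} Finite chains are attained by Jordan blocks. An operator on a nonzero Hilbert space has a nonzero separable reducing subspace, so a unicellular one acts on a separable space. Now apply Theorem \ref{main}. $\qquad\Box$

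\section{Completely distributive lattices and compact operators}

In this section we apply Theorem \ref{generic} to lattices which are not chains. A complete lattice is \textbf{completely distributive} if arbitrary meets distribute over arbitrary joins. This property passes to complete sublattices and to images under maps which preserve all meets and joins. By a theorem of Raney \cite{raney}, see also \cite{long}, it is equivalent to
\begin{equation}\label{cd}
M=\vee\{N:N\tb M\}\qquad\text{for all}\;\;M.
\end{equation}
In such a lattice the relation $\tb$ interpolates. Indeed, if $N\tb M,$ then by (\ref{cd}) some $K\tb M$ satisfies $K\not\le N_-,$ so that $N\tb K\tb M.$

We begin with an obstruction which applies to all Volterra operators.

\begin{lemma}\label{necessary}
If $T$ is a Volterra operator, the atoms of $\Lat{T}$ are one dimensional and its primes are totally ordered.
\end{lemma}
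\textbf{Proof} Let $P$ be a prime. No invariant subspace lies strictly between $P\cap P_-$ and $P,$ so the atom is one dimensional. Since $T$ is quasinilpotent, $TP\subset P\cap P_-.$

Suppose that $P,Q$ are incomparable primes. Then $P\subset Q_-$ and $Q\subset P_-,$ so $T$ maps $P$ and $Q$ into $B=P_-\cap Q_-.$ Choose $u\in P\setminus P_-$ and $v\in Q\setminus Q_-.$ The space $B+\mathbb C(u+v)$ is invariant and is not contained in $P_-,$ so it contains $P.$ Write $u=b+\lambda(u+v)$ with $b\in B.$ Working modulo $Q_-$ we find $\lambda=0.$ Thus $u\in P_-,$ a contradiction. $\qquad\Box$

\bigskip

We keep the notation of section 2. The next lemma plays the role of the density theorem in \cite[section 2]{ele}.

\begin{lemma}\label{density}
Let $\cl L$ be a completely distributive subspace lattice without primes in a separable Banach space $X.$ Then $\overline{\cl Jf}=[f]$ for every $f\in X.$
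\end{lemma}
\textbf{Proof} By Lemma \ref{rank}(ii), every rank one operator in $A$ belongs to $\cl R.$ Let $N\tb[f]$ and $y\in N.$ Choose $M$ with $N\tb M\tb[f].$ Then $f\notin M_-,$ so there is $\phi\in(M_-)^\bot$ with $\phi(f)=1.$ For every $n$ we can interpolate
$$N=N_0\tb N_1\tb\dots\tb N_n=M$$
and choose $u_i\in N_i,$ $\psi_i\in((N_{i-1})_-)^\bot$ with $\psi_i(u_i)=1.$ By Lemma \ref{rank}(i) all the factors in (\ref{chain}) belong to $A.$ So $y\otimes\phi$ is long and $y\in\cl Jf.$ Now (\ref{cd}) gives $[f]\subset\overline{\cl Jf}.$ The reverse inclusion is clear. $\qquad\Box$

\begin{theorem}\label{noprimes}
Every completely distributive subspace lattice without primes in a separable Banach space is equal to $\Lat{T}$ for a nuclear Volterra operator $T.$
\end{theorem}
\textbf{Proof} By Lemma \ref{density} we have $\cl G=\cl F,$ so the lattice is locally triangular. By the same lemma every $M\in\Lat{\cl F}$ is equal to $\vee\{[f]:f\in M\}.$ The conclusion follows from Theorem \ref{generic}. $\qquad\Box$

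\bigskip

A \textbf{CSL} is a subspace lattice $\cl L$ in a Hilbert space whose projections commute. We identify its members with their projections. On a separable Hilbert space every CSL satisfies $\Lat{\Alg{\cl L}}=\cl L$ \cite{arv}. If a projection $q$ commutes with $\cl L,$ the map $K\mapsto Kq$ preserves all meets and joins, and its image $\cl Lq$ is a CSL in the range of $q.$

The atom of a prime $P$ is represented by the projection $E_P=P-PP_-.$ These projections are pairwise orthogonal, and every $K\in\cl L$ either dominates $E_P$ or is orthogonal to it. Conversely, if a nonzero projection $E$ has the latter property, then $P=\wedge\{K\in\cl L:E\le K\}$ satisfies $EP_-=0.$ So $P$ is a prime and $E\le E_P.$

\begin{theorem}\label{csl}
For a completely distributive CSL $\cl L$ in a separable Hilbert space $H$ the following are equivalent:

(i) The atoms of $\cl L$ are one dimensional and its primes are totally ordered.

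(ii) $\cl L=\Lat{T}$ for a trace class Volterra operator $T.$

(iii) $\cl L=\Lat{T}$ for a Volterra operator $T.$
\end{theorem}
\textbf{Proof} By Lemma \ref{necessary} we only have to prove (i)$\Rightarrow$(ii). Write $E_P=e_P\otimes e_P^*$ with $e_P$ a unit vector, and put $p=\sum_PE_P\in A$ and $p^\bot=I-p.$ The CSL $\cl Lp^\bot$ is completely distributive. It has no primes, since by the above discussion any of its atoms would lie under $p.$ Its long operators, extended by zero on $p(H),$ are long operators for $\cl L.$ So Lemma \ref{density} gives $p^\bot f\in\overline{\cl Jf}$ for all $f\in H.$ Since $\cl J$ is an ideal and $a-pap=p^\bot a+pap^\bot,$ we obtain
\begin{equation}\label{continuous}
(a-pap)f\in\overline{\cl Jf}\qquad(a\in A,\;f\in H).
\end{equation}

In particular $S-pSp\in\cl G$ for $S\in\cl F.$ For every finite set $\Phi$ of primes, $(e_P,e_P^*)_{P\in\Phi}$ is a triangular system. If $\pi=\sum_{P\in\Phi}E_P,$ then $\pi S\pi$ belongs to the algebra of this system, exactly as in (\ref{compress}). As $\Phi$ increases, $\pi S\pi\to pSp$ in the trace norm. Hence $\cl L$ is locally triangular.

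Let $M\in\Lat{\cl F}$ and $f\in M.$ Then $\overline{\cl Jf}\subset M,$ so $pf\in M.$ Let $\Sigma$ be the set of primes $Q$ with $e_Q^*(f)\ne0.$ Applying $e_P\otimes e_Q^*$ to $f,$ we see that $e_P\in M$ whenever $P<Q\in\Sigma.$ If $\Sigma$ has a largest element $Q,$ we subtract from $pf$ the other terms of its expansion and get $e_Q\in M.$ Thus $e_P\in M$ whenever $P\le Q\in\Sigma.$ For $a\in A$ the vector $pae_Q$ lies in the closed span of $\{e_P:P\le Q\},$ so $papf\in M.$ By (\ref{continuous}), $af\in M.$ Therefore $\Lat{\cl F}=\Lat{A}=\cl L,$ and Theorem \ref{generic} applies. $\qquad\Box$

\bigskip

We pass to abstract lattices. A subset $D$ of a complete lattice is \textbf{join dense} if every element is the join of a subset of $D.$

\begin{theorem}\label{abstract}
For a completely distributive lattice $L$ the following are equivalent:

(i) $L$ has a countable join dense subset and its primes are totally ordered.

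(ii) $L\cong\Lat{T}$ for a trace class Volterra operator on a separable Hilbert space.

(iii) $L\cong\Lat{T}$ for a Volterra operator on a separable Banach space.
\end{theorem}
\textbf{Proof}

(i)$\Rightarrow$(ii) We first embed $L$ in a product of intervals, following Raney \cite{raney}. Let $D$ be countable and join dense. For each pair $a\tb b$ in $D$ choose, by interpolation, elements $c_r$ indexed by the dyadic rationals in $[0,1],$ such that $c_0=a,$ $c_1=b$ and $c_r\tb c_s$ for $r<s.$ Define
$$h_{a,b}(x)=\sup\{r:c_r\le x\},\qquad\text{with}\;\;\sup\emptyset=0.$$
This map preserves all meets. It also preserves all joins, because if $r<s$ and $c_s\le\vee_ix_i,$ then $c_r\le x_i$ for some $i.$ If $x\not\le z,$ there is $b\in D$ with $b\le x,$ $b\not\le z,$ and by (\ref{cd}) there is $a\in D$ with $a\tb b,$ $a\not\le z.$ Then $h_{a,b}(x)=1$ and $h_{a,b}(z)=0.$ Consequently
$$x\mapsto\bigoplus_{a\tb b}L^2[0,h_{a,b}(x)]$$
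is an isomorphism of $L$ onto a CSL $\cl L$ in a separable Hilbert space.

Choose a unit vector $e_P$ in the range of each atom $E_P$ of $\cl L,$ and put
$$q=I-\sum_PE_P+\sum_Pe_P\otimes e_P^*.$$
This projection commutes with $\cl L.$ The map $K\mapsto Kq$ is injective, since $Ke_P$ determines $KE_P.$ So $\cl Lq\cong L,$ and the atoms $E_Pq$ of $\cl Lq$ have rank one. Now apply Theorem \ref{csl}.

(ii)$\Rightarrow$(iii) This is clear.

(iii)$\Rightarrow$(i) Put $\cl L=\Lat{T}.$ Its primes are totally ordered by Lemma \ref{necessary}. Let $\{y_k\otimes\phi_k\}$ be a countable strongly dense subset of the set of rank one operators in $\Alg{\cl L}.$ For $M\in\cl L$ put
$$M'=\vee\{[y_k]:\phi_k|_M\ne0\}\subset M.$$
Every $y_k\otimes\phi_k$ maps $M$ into $M',$ so every rank one operator in $\Alg{\cl L}$ does. By Lemma \ref{rank}(i), $M'$ contains every $N\tb M.$ Thus $M'=M,$ and the spaces $[y_k]$ are join dense. $\qquad\Box$

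\begin{corollary}\label{compact}
A completely distributive lattice is isomorphic to $\Lat{T}$ for a compact operator $T$ on a separable Hilbert space if and only if it is the direct product of a lattice as in Theorem \ref{abstract}(i), possibly with one element, and at most countably many finite chains.
\end{corollary}
\textbf{Proof} Let $T$ be compact with $\Lat{T}$ completely distributive. Let $X_k$ and $Y_k,$ $k\ge1,$ be the ranges and the kernels of the Riesz idempotents of its nonzero eigenvalues, and put $X_0=\cap_kY_k.$ The spaces $X_k,$ $k\ge0,$ have pairwise zero intersections. Their join is $\cap_k(Y_k\vee\bigvee_{j\ge1}X_j),$ which is the whole space. By complete distributivity, $M\mapsto(M\cap X_k)_{k\ge0}$ is an isomorphism of $\Lat{T}$ onto $\prod_{k\ge0}\Lat{T|_{X_k}}.$ The operator $T|_{X_0}$ has no nonzero eigenvalue, so it is a Volterra operator. For $k\ge1$ distributivity excludes two independent eigenvectors in $X_k,$ so $T|_{X_k}$ is a single Jordan block.

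Conversely, take $T=T_0\oplus\bigoplus_{k\ge1}2^{-k}(I+J_k),$ where $T_0$ is given by Theorem \ref{abstract} and the $J_k$ are nilpotent Jordan blocks of the required sizes. This operator is compact, so its resolvent set is connected and its Riesz idempotents leave every member of $\Lat{T}$ invariant. These idempotents are the orthogonal projections onto the blocks. Hence every invariant subspace splits along the direct sum. $\qquad\Box$

\begin{example}\em
Let $(\Delta,d)$ be a compact metric space and $L$ be the lattice of functions $\Delta\to[0,1]$ with Lipschitz constant at most $1.$ It is a complete sublattice of $[0,1]^\Delta,$ so it is completely distributive. It has no primes, because $f=\vee_n(f-1/n)^+.$ The functions $(r-d(\cdot,x))^+,$ with $r\in[0,1]$ rational and $x$ in a countable dense set, are join dense. So $L$ is attained by a trace class Volterra operator.
\end{example}

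\section{The spectrum of a unicellular operator}

In this section we fix a maximal nest $\cl N$ in an infinite dimensional separable Hilbert space $H,$ and we use the notation of section 2 with $\cl L=\cl N.$ We are going to show that the equality $\Lat{T}=\cl N$ imposes no condition on the spectrum $\sigma(T)$ other than connectedness. In the two lemmas below, $\Gamma$ is a compact connected set with
\begin{equation}\label{disc}
0\in\Gamma\subset\{z\in\mathbb C:|z-1|\le1\}.
\end{equation}

The first lemma is a matrix form of Herrero's theorem on normal limits of nilpotent operators \cite{her}. We include a proof, which starts from matrices of the kind studied by Kahan \cite{kahan}.

\begin{lemma}\label{matrix}
For every $\epsilon>0$ there exist a strictly upper triangular matrix $Q$ and a normal matrix $D$ such that $\|Q-D\|<\epsilon$ and $\sigma(D)$ is an $\epsilon$-dense subset of $\Gamma.$
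\end{lemma}
\textbf{Proof} Consider the strictly upper triangular $n\times n$ matrix with entries $1/(j-i)$ for $i<j.$ Its imaginary part has norm at most $\pi/2$ by Hilbert's inequality. The norm of its real part tends to infinity, as one sees on a constant vector. After scaling we obtain strictly upper triangular matrices $V_n$ with $\|\mathrm{Re}\,V_n\|=1$ and $\|\mathrm{Im}\,V_n\|\to0.$ The matrix $B_n=(\mathrm{Re}\,V_n)^2$ is positive of norm one, and $\delta_n=\|V_n^2-B_n\|\to0.$

Every $t\in(0,1)$ is within $\delta_n$ of $\sigma(B_n).$ Otherwise the circle $|z|=t$ would miss the spectrum of every matrix on the segment from $B_n$ to $V_n^2,$ and the number of eigenvalues outside the circle would be constant on this segment. But this number is positive for $B_n$ and zero for $V_n^2.$

The open $\epsilon/4$-neighbourhood of $\Gamma$ is connected, so it contains a path which starts at $0$ and visits a finite $\epsilon/4$-dense subset of $\Gamma.$ By Weierstrass' theorem there is a polynomial $q$ with $q(0)=0$ such that the Hausdorff distance between $q([0,1])$ and $\Gamma$ is less than $\epsilon/3.$ Put $Q=q(V_n^2),$ and obtain $D$ from the normal matrix $q(B_n)$ by moving each eigenvalue to a nearest point of $\Gamma.$ For large $n$ these matrices have the required properties. $\qquad\Box$

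\begin{lemma}\label{robust}
Suppose that $S\in\cl F$ passes a test $C.$ There exists $\eta>0$ with the following property: if $D\in B(H)$ is normal, $\sigma(D)\subset\Gamma,$ $SD=DS=0$ and $\|T-S-D\|\le\eta,$ then $T$ passes $C.$
\end{lemma}
\textbf{Proof} Let $\cl M$ be the $w^*$-compact set of complex measures on $\Gamma$ of norm at most one. We claim that the continuous functions
$$F_n(\omega,\nu)=\omega(S^n)+\int z^n\,d\nu,\qquad n\ge1,$$
have no common zero on $C\times\cl M.$ Suppose that $(\omega,\nu)$ is one, and let $S^d=0.$ Then $\int z^n\,d\nu=0$ for $n\ge d.$ For $t>0$ the function $(z+t)^{-d}$ is a uniform limit of polynomials on the disc in (\ref{disc}), so
$$\int z^n\Big(\frac{z}{z+t}\Big)^d\,d\nu=0\qquad(n\ge1).$$
We have $|z/(z+t)|\le1$ on $\Gamma.$ Letting $t\to0$ and using dominated convergence, we get $\int z^n\,d\nu=0$ for all $n\ge1.$ Hence $\omega(S^n)=0$ for all $n\ge1,$ which contradicts the hypothesis.

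By compactness there exist $r\in\mathbb N$ and $\gamma>0$ with $\max_{n\le r}|F_n|\ge\gamma$ on $C\times\cl M.$ Let $D$ be as in the statement and $\omega\in C.$ The functional $h\mapsto\omega(h(D))$ on the continuous functions on $\Gamma$ is given by some $\nu\in\cl M.$ Since $(S+D)^n=S^n+D^n,$ we have
$$\max_{1\le n\le r}|\omega((S+D)^n)|\ge\gamma.$$
As $\|D\|\le2,$ there is $\eta>0,$ depending only on $r,\gamma$ and $\|S\|,$ such that $\|T-S-D\|\le\eta$ implies $\|T^n-(S+D)^n\|<\gamma$ for $n\le r.$ $\qquad\Box$

\begin{theorem}\label{spectrum}
For a nonempty compact set $\Gamma\subset\mathbb C$ the following are equivalent:

(i) $\Gamma$ is connected.

(ii) There is an operator $T\in B(H),$ which is the sum of a normal and a compact operator, such that $\Lat{T}=\cl N$ and $\sigma(T)=\Gamma.$

(iii) $\Gamma$ is the spectrum of a unicellular operator.
\end{theorem}
\textbf{Proof} The implication (ii)$\Rightarrow$(iii) is clear, and (iii)$\Rightarrow$(i) follows from the Riesz decomposition. Suppose that $\Gamma$ is connected. Replacing $T$ by $\alpha T+\beta I$ with $\alpha\ne0$ does not change its lattice, so we may assume (\ref{disc}).

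The nest $\cl N$ is infinite. So, given a finite dimensional space $E\subset H$ and $d\in\mathbb N,$ we can choose $N_0<\dots<N_d$ in $\cl N$ with $\dim(N_i\ominus N_{i-1})>\dim E,$ and then unit vectors $\xi_i\in N_i\ominus N_{i-1}$ orthogonal to $E.$ We have $\xi_i\otimes\xi_j^*\in\cl R$ for $i<j.$ Thus the matrices $Q,D$ of Lemma \ref{matrix} can be realized on a subspace orthogonal to $E,$ and extended by zero, in such a way that $Q\in\cl F.$

Let $(C_m)_{m\ge1}$ be the tests of Lemma \ref{countable}. Put $S_0=Q_0=D_0=0$ and $\eta_0=1.$ At step $m\ge1$ we make three choices.

(a) By Lemmas \ref{dense} and \ref{nest}, we choose $S_m\in\cl F$ which passes $C_m$ and satisfies $\|S_m-S_{m-1}-Q_{m-1}\|<\eta_{m-1}/4.$

(b) We choose $0<\eta_m\le\eta_{m-1}/2$ as in Lemma \ref{robust} for $S_m$ and $C_m.$

(c) We choose $Q_m\in\cl F$ and $D_m$ as in Lemma \ref{matrix} with $\epsilon=\eta_m/4.$ We realize them on a finite dimensional space $H_m$ which is orthogonal to $H_j$ for $1\le j<m,$ and to the ranges of $S_j$ and $S_j^*$ for $j\le m.$

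The finite rank operators $K_m=S_m-S_{m-1}-D_{m-1}$ satisfy $\|K_m\|<\eta_{m-1}/2.$ So $K=\sum_mK_m$ is compact. The orthogonal sum $D=\sum_mD_m$ is normal, and both its spectrum and its essential spectrum are equal to $\Gamma.$ Put $T=D+K.$ Since
$$S_m=\sum_{j<m}D_j+\sum_{j\le m}K_j,$$
the sequence $(S_m)$ converges strongly to $T,$ and so $\cl N\subset\Lat{T}.$ Moreover
$$\Big\|T-S_m-\sum_{j\ge m}D_j\Big\|\le\sum_{j>m}\|K_j\|\le\eta_m.$$
The operator $\sum_{j\ge m}D_j$ is normal with spectrum in $\Gamma,$ and by (c) both of its products with $S_m$ are zero. By Lemma \ref{robust}, $T$ passes every $C_m.$ Lemmas \ref{countable} and \ref{nest} give $\Lat{T}=\cl N.$

The essential spectrum of $T$ is $\Gamma.$ If $\lambda\in\sigma(T)\setminus\Gamma,$ then $T-\lambda I$ is a noninvertible Fredholm operator of index zero, so $T\xi=\lambda\xi$ for some $\xi\ne0.$ Then $\mathbb C\xi\in\cl N.$ Each $S_m$ is nilpotent and leaves this line invariant, so $S_m\xi=0.$ Hence $T\xi=0$ and $\lambda=0\in\Gamma,$ a contradiction. Therefore $\sigma(T)=\Gamma.$ $\qquad\Box$

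\end{document}
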